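\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{natbib}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\T}{\mathsf{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Es}{\bar{\mathbb{E}}}
\newcommand{\Ps}{\bar{\mathbb{P}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\p}{\partial}

\begin{document}

\title{Asymptotic Distribution of the Score and the Maximum Likelihood Estimator in General Hidden Markov Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A partially observed Markov chain on a general state space is shown to be locally asymptotically normal if its kernel is differentiable in quadratic mean and, at the true parameter, it is ergodic and satisfies a qualitative irreducibility condition. The last requirement is automatic for hidden Markov models with positive observation densities. No compactness, uniform minorization, mixing rate or rate of filter stability is assumed. Under polynomial mixing, identifiability, nonsingular information and a moment bound on first derivatives, the maximum likelihood estimator is shown to be asymptotically normal and efficient, and the Wilks and Bernstein--von Mises theorems are obtained. All conditions are verified for stochastic volatility, for Poisson counts with a latent autoregression, and for the exponential Hawkes process observed through bin counts.
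\end{abstract}

\section{Introduction}\label{sec:intro}

Hidden Markov models have been fitted by maximum likelihood for sixty years, beginning with \cite{BP66}. Many of the models now in use have an unbounded state space. Examples are stochastic volatility models \citep{Tay86}, count series driven by a latent process \citep{Zeg88}, and Hawkes processes \citep{Haw71} for which only the counts on a time grid are recorded \citep{CL22,CKS24}. Their likelihoods can be evaluated by simulation. Standard errors and likelihood ratio tests, however, require a large sample theory.

That theory is well developed when the state space is finite or behaves as if it were compact. For finitely many states, \cite{BR96} proved local asymptotic normality and \cite{BRR98} proved asymptotic normality of the maximum likelihood estimator (MLE); see \cite{KS19} for switching autoregressions. \cite{JP99} and \cite{DMR04} allow general state spaces, but require a transition density that is bounded above and away from zero. This excludes even a Gaussian autoregression. Without such a bound, consistency was established by \cite{DMOV11}; see also \cite{DM12}. Limit distributions on unbounded state spaces are studied by \cite{Fuh06} and \cite{FP24} through the filter and its derivatives, under geometric ergodicity and higher order smoothness. Parts of the first of these papers were disputed by \cite{Jen10}. To our knowledge, it has remained open whether an ergodic hidden Markov model with a smooth kernel is locally asymptotically normal in general, and no general limit theorem for the MLE is available without geometric ergodicity. The usual proof expands the likelihood to second order. It therefore needs stability of the filter, and of two of its derivatives, when the filter is run at a parameter which did not generate the data.

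We avoid this in a way that resembles the score test for marks in Hawkes processes of \cite{CDPR19}. They had no likelihood theory for their full model. Instead they worked with the score under the null hypothesis, where it is a martingale with an ergodic bracket, and treated local alternatives as perturbations of the null process. Here the intractable object is the filter at a wrong parameter, and we likewise evaluate a score only under the parameter that generates the data. The score of the observations is a projection of the martingale score of the complete data. We show that its variance becomes subadditive once the first and last hidden states are revealed. This alone gives a martingale approximation. A separate argument shows that the two revealed states can be hidden again. The MLE is then handled by letting each parameter value serve in turn as the null hypothesis.

Several ingredients come from earlier work. The link between local asymptotic normality under loss of information and a conditional central limit theorem is due to \cite{LY88}, and was used for finite state models by \cite{BR96}. That positive observation densities preserve irreducibility under conditioning is an insight of \cite{vH09}. The passage from local asymptotic normality to the MLE follows the scheme of \cite{IH81}.

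The model is as follows. All spaces are standard Borel. The parameter set $\Theta\subset\R^d$ is compact and convex, and the true value $\theta^*$ is an interior point. Under $\PP_\theta$ the initial state $X_0$ has law $\nu_\theta$ and, with $\F_t=\sigma(X_0,Z_1,\dots,Z_t)$,
\begin{equation}\label{eq:model}
\PP_\theta(Z_t\in dz\mid\F_{t-1})=K_\theta(X_{t-1},dz),\qquad t\ge1 .
\end{equation}
The state $X_t$ and the observation $Y_t$ are fixed measurable functions of $Z_t$, and only $Y_{1:n}=(Y_1,\dots,Y_n)$ is seen. An ordinary hidden Markov model has $Z_t=(X_t,Y_t)$. We write $Q_\theta$ for the transition kernel of $(X_t)$, and omit the subscript when $\theta=\theta^*$. For probability measures, $\|\mu-\mu'\|=\sup_A|\mu(A)-\mu'(A)|$. The constant $C$ may change from line to line.

Section \ref{sec:splice} introduces the irreducibility condition and verifies it for two broad classes of models (Proposition \ref{prop:splice}). Section \ref{sec:lik} sets up the likelihood and the examples. Section \ref{sec:score} defines the score and proves subadditivity (Proposition \ref{prop:sub}). Local asymptotic normality is stated in Section \ref{sec:lan} (Theorem \ref{thm:lan}), and the limit theory for the MLE in Section \ref{sec:mle} (Theorem \ref{thm:mle}). Section \ref{sec:concl} describes what is left open. The longer proofs are in the Appendices.

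\section{Irreducibility given the observations}\label{sec:splice}

Suppose that $Q$ has an invariant probability $\pi$, and let $\Ps$ be the law of the corresponding stationary chain indexed by $\mathbb Z$. Let $P_m$ be the law of $(X_0,Y_{1:m},X_m)$ under $\Ps$. Define a second law by drawing the two end states independently given the observations:
\[
\tilde P_m(dx,dy,dx')=\Ps(Y_{1:m}\in dy)\,\Ps(X_0\in dx\mid Y_{1:m}=y)\,\Ps(X_m\in dx'\mid Y_{1:m}=y).
\]
Let $\sigma_m$ be the mass of the part of $\tilde P_m$ that is singular with respect to $P_m$. Informally, $\sigma_m$ is the chance that no hidden path compatible with the observations joins the two draws.

\begin{condition}\label{c:erg}
\textbf{Conditions on the chain at $\theta^*$.}
\begin{enumerate}[(i)]
\item $\beta_n:=\int\|Q^n(x,\cdot)-\pi\|\,\pi(dx)\to0$ and $\|\nu Q^n-\pi\|\to0$.
\item $\inf_m\sigma_m=0$.
\end{enumerate}
\end{condition}

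Part (i) holds for every aperiodic positive Harris chain, whatever its initial law.

\begin{prop}\label{prop:splice}
Under Condition \ref{c:erg}(i), either of the following implies Condition \ref{c:erg}(ii).
\begin{enumerate}[(a)]
\item Given $X_0=x$, the pair $(X_1,Y_1)$ has law $Q(x,dx')g(x,x',y)\mu(dy)$, where $\mu$ is $\sigma$-finite and $g>0$.
\item The laws of $(X_1,Y_1)$ given $X_0=x$ are mutually equivalent as $x$ varies.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $q_j$ be the density of the absolutely continuous part of the stationary law of $(X_0,X_j)$ with respect to $\pi\otimes\pi$. Then $\pi\otimes\pi(q_j=0)\le\beta_j$. By Markov's inequality, the sets
\[
G=\{x:\pi(q_j(x,\cdot)>0)>1/2\},\qquad G'=\{x':\pi(q_j(\cdot,x')>0)>1/2\}
\]
both have $\pi$-measure at least $1-2\beta_j$. Put $m=2j$. The law of $(X_0,X_m)$ dominates the measure with density $\int q_j(x,u)q_j(u,x')\pi(du)$, and this density is positive on $G\times G'$. Since $g>0$, the law $P_m$ is equivalent to the product of the law of $(X_0,X_m)$ with $\mu^{\otimes m}$. Hence, on the set $\{x\in G,\ x'\in G'\}$,
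\[
\tilde P_m\ll\pi\otimes\mu^{\otimes m}\otimes\pi\ll P_m ,
\]
where the first relation comes from Bayes' formula. Both end states have law $\pi$ under $\tilde P_m$, so $\sigma_{2j}\le4\beta_j\to0$.

(b) Here $P_1$ is equivalent to the product of $\pi$ with the law of $(Y_1,X_1)$. In particular the law of $X_0$ given $Y_1$ is absolutely continuous with respect to $\pi$. Thus $\tilde P_1\ll P_1$ and $\sigma_1=0$.
\end{proof}

\begin{remark}
Case (b) covers a hidden chain with a positive transition density and an arbitrary observation mechanism, including rounding and censoring. Note also that $\sigma_m\le\|\tilde P_m-P_m\|$, which is the mean distance between the filters for $X_m$ with and without knowledge of $X_0$. So Condition \ref{c:erg}(ii) holds whenever the filter is stable in this sense, at any rate.
\end{remark}

\section{Likelihood for partially observed chains}\label{sec:lik}

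Assume that $K_\theta(x,dz)=k_\theta(x,z)K(x,dz)$ and $\nu_\theta(dx)=k^0_\theta(x)\nu(dx)$, with jointly measurable densities. The likelihood ratios of $\theta$ to $\theta^*$, for the complete data and for the observations, are
\begin{equation}\label{eq:lik}
L^c_n(\theta)=k^0_\theta(X_0)\prod_{t=1}^nk_\theta(X_{t-1},Z_t),\qquad L_n(\theta)=\E[L_n^c(\theta)\mid Y_{1:n}].
\end{equation}
One regular conditional distribution is used for all $\theta$. In a model given by densities, Bayes' formula shows that $L_n$ is the ratio of the usual integrated likelihoods.

\begin{condition}\label{c:dqm}
\textbf{Smoothness at $\theta^*$.} As $\theta\to\theta^*$:
\begin{enumerate}[(i)]
\item $\sqrt{k_\theta}=1+\frac12(\theta-\theta^*)^\T s+o(|\theta-\theta^*|)$ in $L^2(\pi\otimes K)$, for some square integrable $\R^d$-valued function $s$;
\item $L_j^c(\theta)\to1$ in $\PP$-probability, for each fixed $j$.
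\end{enumerate}
\end{condition}

The following criterion is of a standard type. It is proved in Appendix \ref{app:lem}.

\begin{lem}\label{lem:dqm}
Let $k_\theta$ and $k_\theta^0$ be positive and continuously differentiable in $\theta$, and put $s_\theta=\p_\theta\log k_\theta$. Suppose that a probability $\lambda$ satisfies
\[
\sup_{\theta\in\Theta}\iint|s_\theta(x,z)|^pK_\theta(x,dz)\lambda(dx)<\infty\quad\text{for some }p>2 .
\]
Then, at each interior $\theta$, the map $\theta\mapsto\sqrt{k_\theta}$ is differentiable in $L^2(\lambda\otimes K)$, and $\int s_\theta(x,z)K_\theta(x,dz)=0$ for $\lambda$-almost all $x$. If $\lambda=\pi$, Condition \ref{c:dqm} holds with $s=s_{\theta^*}$.
\end{lem}

\begin{example}\label{ex:ar}
Let $(X_t)$ be a stationary Gaussian autoregression of order one with mean $\mu$, variance $\gamma>0$ and coefficient $\phi\in(-1,1)$, and let $\theta=(\mu,\gamma,\phi)$. Given the states, the $Y_t$ are independent. They are $\N(0,e^{X_t})$ in the stochastic volatility model, and Poisson with mean $e^{X_t}$ in the count model.
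\end{example}

\begin{example}\label{ex:hawkes}
Consider a Hawkes process started empty at time $0$, with immigration rate $\eta>0$, branching ratio $\vartheta\in(0,1)$ and delay density $w(\cdot;\alpha)$. Let $\theta=(\eta,\vartheta,\alpha)$, and let $Y_t$ be the number of events in $(t-1,t]$. Assume that $w$ is positive on $(0,\infty)$ and continuously differentiable in $\alpha$, and that for some $p>2$
\begin{equation}\label{eq:w}
\int_0^\infty u\,w(u;\alpha^*)du<\infty,\qquad \sup_\alpha\int_0^\infty|\p_\alpha\log w(u;\alpha)|^pw(u;\alpha)du<\infty .
\end{equation}
In the cluster representation of \cite{HO74}, each event has a Poisson$(\vartheta)$ number of children, born after independent delays with density $w$. Let $X_t$ be the finite set of residual waiting times of those children who are born after $t$ to parents born by time $t$. Let $Z_t$ record $X_{t-1}$, the $M_t$ immigrants in $(t-1,t]$, and the list of delays attached to each event in $(t-1,t]$. Then \eqref{eq:model} holds and
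\[
k_\theta(X_{t-1},Z_t)=\Big(\frac{\eta}{\eta^*}\Big)^{M_t}e^{\eta^*-\eta}\prod_{i=1}^{Y_t}\Big\{e^{\vartheta^*-\vartheta}\prod_{u\in\text{list }i}\frac{\vartheta w(u;\alpha)}{\vartheta^*w(u;\alpha^*)}\Big\}.
\]
\end{example}

\section{The Score}\label{sec:score}

Assume Condition \ref{c:dqm}(i) and work under $\Ps$. Put $s_t=s(X_{t-1},Z_t)$ and $I=\Es[s_1s_1^\T]$. Differentiating $\int k_\theta(x,z)K(x,dz)=1$ in $L^1(\pi)$ shows that the $s_t$ are martingale differences. For $i<j$ let $\G_{i,j}=\sigma(X_i,Y_{i+1:j},X_j)$ and
\[
S_{i,j}=\sum_{t=i+1}^js_t,\qquad A_{i,j}=\Es[S_{i,j}\mid Y_{i+1:j}],\qquad B_{i,j}=\Es[S_{i,j}\mid\G_{i,j}].
\]
Apart from the contribution of the initial law, these are the scores of the complete data, of the observations, and of the observations together with both end states. Write $V_n=\Es[B_{0,n}B_{0,n}^\T]$ and $x^{\otimes2}=xx^\T$.

\begin{prop}\label{prop:sub}
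For $t_0<\dots<t_q$, the vectors $B_{t_{i-1},t_i}$ are martingale differences and
\begin{equation}\label{eq:pyth}
\Es\Big[\Big(\sum_{i=1}^qB_{t_{i-1},t_i}-B_{t_0,t_q}\Big)^{\otimes2}\Big]=\sum_{i=1}^qV_{t_i-t_{i-1}}-V_{t_q-t_0}.
\end{equation}
The limit $J=\lim_nV_n/n$ exists, and $0\le J\le I$.
\end{prop}

\begin{proof}
By the Markov property, the conditional mean of $B_{i,j}$ given the past up to time $i$ is $\Es[B_{i,j}\mid X_i]=\Es[S_{i,j}\mid X_i]=0$. This is the first claim.

Let $\mathcal H=\bigvee_i\G_{t_{i-1},t_i}$. Given $X_{t_0},\dots,X_{t_q}$, the blocks $(Z_t)_{t_{i-1}<t\le t_i}$ are independent, and the law of each depends only on its two end states. Conditioning each block on its own observations preserves the product form. Thus the blocks are independent given $\mathcal H$, and the conditional law of the $i$th is its law given $\G_{t_{i-1},t_i}$. In particular
\[
\Es[S_{t_0,t_q}\mid\mathcal H]=\sum_iB_{t_{i-1},t_i}.
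\]
Since $\G_{t_0,t_q}\subset\mathcal H$, the vector $B_{t_0,t_q}$ is an orthogonal projection of this sum, and \eqref{eq:pyth} follows.

Taking $q=2$ shows that $c^\T V_nc$ is subadditive for every $c\in\R^d$. Fekete's lemma and polarization give the limit. Finally $V_n\le nI$.
\end{proof}

Fix Borel versions of the $A_{i,j}$, put $b_n=\lfloor\sqrt n\rfloor$, and define the normalized score
\begin{equation}\label{eq:Delta}
\Delta_n=n^{-1/2}A_{b_n,n}.
\end{equation}
The first $b_n$ observations are discarded only to accommodate an arbitrary initial law. Under $\Ps$, it follows from \eqref{eq:pyth} and Lemma \ref{lem:ends} below that $\Delta_n-n^{-1/2}A_{0,n}\to0$ in $L^2$.

\section{Asymptotic Distribution of the Score}\label{sec:lan}

The first theorem needs nothing beyond Conditions \ref{c:erg} and \ref{c:dqm}, which are checked for the examples in Appendix \ref{app:lem}.

\begin{lem}\label{lem:ex1}
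Examples \ref{ex:ar} and \ref{ex:hawkes} satisfy Conditions \ref{c:erg} and \ref{c:dqm}.
\end{lem}

\begin{thm}\label{thm:lan}
Let Conditions \ref{c:erg} and \ref{c:dqm} hold. Then $n^{-1}\Es[A_{0,n}^{\otimes2}]\to J$. For every sequence $h_n\to h$ in $\R^d$, with $\theta_n=\theta^*+h_n/\sqrt n$,
\begin{equation}\label{eq:lan}
\log L_n(\theta_n)=h^\T\Delta_n-\tfrac12h^\T Jh+o_\PP(1).
\end{equation}
Moreover $\Delta_n\to^d\N(0,J)$ under $\PP$, and $\Delta_n\to^d\N(Jh,J)$ under $\PP_{\theta_n}$.
\end{thm}

Appendix \ref{app:lan} contains the proof. If $J$ is nonsingular, the score statistic $\Delta_n^\T J^{-1}\Delta_n$ is therefore asymptotically $\chi^2_d$ under $\theta^*$. Under $\theta_n$ it is asymptotically non-central $\chi_d^2$ with non-centrality $h^\T Jh$.

\begin{remark}\label{rem:counter}
Condition \ref{c:erg}(ii) cannot be omitted. Let the $X_t$ be independent signs with mean $\theta$, let $\theta^*=0$, and observe $Y_t=X_{t-1}X_t$. This is a version of the classical example of an unstable filter \citep{Kai75}. All the other conditions hold, but $\sigma_m=1/2$. The observations determine the states up to a common sign, so
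\[
L_n(h/\sqrt n)=e^{-h^2/2}\cosh\Big(hn^{-1/2}\sum_{t=0}^nX_t\Big)+o_\PP(1).
\]
This is not of the form \eqref{eq:lan} for any $\Delta_n$ and $J$.
\end{remark}

\begin{remark}\label{rem:nonsing}
The matrix $J$ is nonsingular if some statistics $T_n(Y_{1:n})$ satisfy $\sup_\theta\E_\theta|T_n-\tau(\theta)|^2\le C/n$, where $\tau$ has a derivative $\dot\tau$ of rank $d$ at $\theta^*$. Indeed, if $Jh=0$, then \eqref{eq:lan} and Scheff\'e's lemma show that the laws of $Y_{1:n}$ under $\theta^*$ and $\theta^*+h/\sqrt n$ merge in total variation. Chebyshev's inequality under each law then gives $|\dot\tau h|\le4\sqrt C$. The same bound applies to every multiple of $h$, so $h=0$.
\end{remark}

\section{Asymptotic Distribution of the MLE}\label{sec:mle}

To locate the global maximum of the likelihood we need assumptions away from $\theta^*$. They involve neither the filter nor second derivatives.

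\begin{condition}\label{c:glob}
\textbf{Conditions on $\Theta$.} There are $p>2$ and $a>0$ with
\begin{equation}\label{eq:pa}
\frac1p+\frac1{2a}<\frac1d
\end{equation}
for which the following hold.
\begin{enumerate}[(i)]
\item The densities $k_\theta$ and $k^0_\theta$ are positive and continuously differentiable in $\theta$, $\sup_\theta\E_\theta|\p_\theta\log k_\theta^0(X_0)|^p<\infty$, and
\[
\sup_{\theta,\theta'\in\Theta}\ \sup_{t\ge0}\ \E_{\theta'}\int|s_\theta(X_t,z)|^pK_\theta(X_t,dz)<\infty .
\]
\item Each $Q_\theta$ has an invariant probability $\pi_\theta$, and
\[
\sup_{\theta\in\Theta}\ \sup_{t\ge0}\ \E_\theta\|Q_\theta^n(X_t,\cdot)-\pi_\theta\|\le Cn^{-a},\qquad n\ge1 .
\]
\item For $\theta\ne\theta^*$, the stationary law of $(Y_t)$ under $\theta$ differs from that under $\theta^*$.
\end{enumerate}
\end{condition}

\begin{lem}\label{lem:ex2}
Condition \ref{c:glob} holds, and $J$ is nonsingular, in both models of Example \ref{ex:ar} and in Example \ref{ex:hawkes} with $w(u;\alpha)=\alpha e^{-\alpha u}$. For a general $w$ in Example \ref{ex:hawkes}, part (i) holds with the $p$ of \eqref{eq:w}, and part (ii) holds if $\sup_\alpha\int u^{1+a}w(u;\alpha)du<\infty$.
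\end{lem}

\begin{thm}\label{thm:mle}
Let Conditions \ref{c:erg} and \ref{c:glob} hold, so that Condition \ref{c:dqm} holds too, and suppose that $J$ is nonsingular. Let $\hat\theta_n$ be any measurable maximizer of $L_n$ over $\Theta$. Then, under $\PP$:
\begin{enumerate}[(i)]
\item $\sqrt n(\hat\theta_n-\theta^*)=J^{-1}\Delta_n+o_\PP(1)\to^d\N(0,J^{-1})$;
\item $2\log L_n(\hat\theta_n)\to^d\chi^2_d$;
\item for any prior with a continuous density on $\Theta$ that is positive at $\theta^*$, the posterior law of $\sqrt n(\theta-\hat\theta_n)$ converges to $\N(0,J^{-1})$ in total variation, in probability.
\end{enumerate}
\end{thm}

Lemma \ref{lem:ex2} is proved in Appendix \ref{app:lem}, and Theorem \ref{thm:mle} in Appendix \ref{app:mle}. By (i) and Theorem \ref{thm:lan}, the MLE is regular and attains the bound in H\'ajek's convolution theorem \citep[Chapter II]{IH81}.

\begin{remark}
If $\hat\theta_n$ is already known to be consistent, for instance from \cite{DMOV11}, the theorem may be applied to a small closed ball around $\theta^*$. Conclusions (i) and (ii) then need Condition \ref{c:glob}(i) and (ii) only on that ball. Identifiability on a small ball follows from \eqref{eq:sep} below.
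\end{remark}

\begin{remark}
The likelihood is often computed from an initial law other than the true one. In case (a) of Proposition \ref{prop:splice} this is harmless. Suppose that the data start from a law $\nu'$ with $\|\nu'Q^n-\pi\|\to0$, and let $E$ be an event in $\sigma(Y_1,Y_2,\dots)$ that is null under $\nu$. Write $E_y$ for its section at $Y_{1:j}=y$. Since $g>0$, for $\nu Q^j$-almost every $x$ the sections $E_y$ are null for the chain started at $x$, for $\mu^{\otimes j}$-almost every $y$. So under $\nu'$ the event $E$ has probability at most $\|\nu'Q^j-\nu Q^j\|\to0$. Remainder terms that are $o_\PP(1)$ therefore remain so under $\nu'$. The limit law of $\Delta_n$ is also unchanged, and (i)--(iii) continue to hold.
\end{remark}

\section{Conclusions and Open Questions}\label{sec:concl}

Differentiability in quadratic mean implies local asymptotic normality for independent observations and for fully observed ergodic chains. Theorem \ref{thm:lan} extends this to ergodic hidden Markov models with positive observation densities, and to degenerate schemes such as the binning of a point process. Theorem \ref{thm:mle} justifies the usual likelihood inference on unbounded state spaces, with polynomial mixing in place of geometric ergodicity.

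Theorem \ref{thm:mle} asks for more than $d$ moments of the complete data score. The classical results for compact state spaces use two moments together with second derivatives, so the two sets of smoothness assumptions are not nested. We do not know whether \eqref{eq:pa} can be relaxed. Misspecified kernels are outside the method, because the complete data score is then no longer a martingale. For Hawkes processes, delays with infinite mean are not covered, and for kernels other than the exponential one must still check identifiability and nonsingularity of $J$, for example by Remark \ref{rem:nonsing}.

\appendix

\section{Proofs of Lemmas \ref{lem:dqm}, \ref{lem:ex1} and \ref{lem:ex2}}\label{app:lem}

\begin{proof}[Proof of Lemma \ref{lem:dqm}]
Let $\theta_j\to\theta$. By Scheff\'e's lemma $k_{\theta_j}\to k_\theta$ in $L^1(\lambda\otimes K)$, so this sequence is uniformly integrable. For any set $E$, H\"older's inequality gives
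\[
\int_E|s_{\theta_j}|^2k_{\theta_j}\,d(\lambda\otimes K)\le C\Big(\int_Ek_{\theta_j}\,d(\lambda\otimes K)\Big)^{1-2/p}.
\]
By Vitali's theorem, the pointwise derivative $\frac12s_\theta\sqrt{k_\theta}$ of $\sqrt{k_\theta}$ is continuous in $L^2(\lambda\otimes K)$. Integrating it along segments proves differentiability in $L^2$. Hence $k_\theta$ is differentiable in $L^1$ with derivative $s_\theta k_\theta$, and the centering follows from $\int k_\theta(x,z)K(x,dz)=1$. Condition \ref{c:dqm}(ii) holds by pointwise continuity.
\end{proof}

\begin{proof}[Proof of Lemmas \ref{lem:ex1} and \ref{lem:ex2}]
Bounds are uniform on the compact set $\Theta$. Theorem \ref{thm:lan}, whose proof does not use these lemmas, enters only in Step 5.

\textbf{Step 1. The autoregression.} The transition density is positive, so Proposition \ref{prop:splice}(b) applies. The scores are polynomials of degree two in the states, with bounded coefficients, so the moment bounds hold for every $p$. Comparison of two normal laws gives $\|Q_\theta^n(x,\cdot)-\pi_\theta\|\le C(1+|x|)\rho^n$ for some $\rho<1$. With Lemma \ref{lem:dqm}, this proves Conditions \ref{c:erg}, \ref{c:dqm} and \ref{c:glob}(i),(ii), for all $p$ and $a$.

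\textbf{Step 2. Moments for the Hawkes process.} The size $N$ of a cluster is the total progeny of a subcritical Poisson branching process, and has bounded moments of every order. The $j$th cumulant of the stationary count in a unit interval is at most $\eta\E N^j$. The process started empty is dominated by the stationary one. So all moments of $Y_t$ are bounded, for either start.

Let $x_+$ be the number of points of a state $x$ in $(0,1]$. Under $K_\theta(x,\cdot)$, the count in the next bin is at most the total progeny of these points and of the immigrants. Its $j$th moment is thus at most $C(1+x_+)^j$.

Reveal the immigrants of the bin first, and then the lists of delays in the chronological order of the events. The lists are independent and identically distributed, and the count is a stopping time for them. The score $s_\theta$ is the sum of a Poisson score and of the scores of the lists up to this stopping time. By \eqref{eq:w}, the score of one list has a bounded $p$th moment, and it is centered by Lemma \ref{lem:dqm} applied to a single list. For independent, identically distributed, centered $\xi_i$, a stopping time $\tau$ and $p\ge2$, one has
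\[
\E\Big|\sum_{i\le\tau}\xi_i\Big|^p\le C_p\,\E|\xi_1|^p\,\E\tau^{p/2}
\]
\citep[Section 1.5]{Gut09}. Hence $\int|s_\theta(x,z)|^pK_\theta(x,dz)\le C(1+x_+)^{p/2}$. Since $(X_t)_+\le Y_{t+1}$, this gives Condition \ref{c:glob}(i) and the hypothesis of Lemma \ref{lem:dqm} with $\lambda=\pi$.

\textbf{Step 3. Mixing for the Hawkes process.} Let $\pi_\theta$ be the law of the state of the stationary process. That state is a finite set when the delays have finite mean. Couple the chain started from $X_t$ with a stationary chain, by giving them the same immigrants and clusters after time $t$. They agree at time $t+n$ unless, in one of them, a cluster begun before $t$ lasts beyond $t+n$. Writing $D$ for the duration of a cluster, we obtain
\[
\E_\theta\|Q_\theta^n(X_t,\cdot)-\pi_\theta\|\le2\eta\,\E(D-n)^+ ,
\]
for the empty and for the stationary start. Now $D$ is at most the sum of the $N-1$ delays in the cluster, which are independent of $N$. At $\theta^*$, \eqref{eq:w} gives $\E D<\infty$, and Condition \ref{c:erg}(i) follows. If the delays have bounded moments of order $1+a$, so does $D$. Then $\E(D-n)^+\le Cn^{-a}$, which is Condition \ref{c:glob}(ii).

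\textbf{Step 4. Irreducibility for the Hawkes process.} All Poisson processes on $(0,\infty)$ with a positive integrable intensity function have equivalent laws. Let $\Pi$ be one of these laws. Under $\Ps$, given the events up to time $0$, the state $X_0$ is such a process. Hence $\pi\ll\Pi$.

Let $x$ be a state with no point beyond $m$. Let $y\ne0$ be a vector of $m$ counts, each at least the number of points of $x$ in the corresponding bin. Given $X_0=x$, there is a positive probability that the immigrants bring the counts exactly to $y$ and that no event in $(0,m]$ has a child in $(0,m]$. Given this event and the event times $t_i\in(0,m]$, the state $X_m$ is Poisson with the positive intensity $u\mapsto\vartheta^*\sum_iw(m+u-t_i;\alpha^*)$. As $Y_{1:m}$ is discrete, it follows that
\[
\Ps(X_m\in\cdot\mid Y_{1:m}=y)\ll\pi\ll\Pi\ll\Ps(X_m\in\cdot\mid X_0=x,Y_{1:m}=y).
\]
The laws $P_m$ and $\tilde P_m$ have the same $(x,y)$ marginal. Therefore
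\[
\sigma_m\le\Ps(X_0\text{ has a point beyond }m)+e^{-\eta^*m}\to0 .
\]
This completes the proof of Lemma \ref{lem:ex1}.

\textbf{Step 5. Identification.} In the volatility model, the mean, variance and lag one covariance of $\log Y_t^2$ are $\mu+c_1$, $\gamma+c_2$ and $\phi\gamma$, with known constants $c_1,c_2$. In the count model, the means of $Y_1$, $Y_1(Y_1-1)$ and $Y_1Y_2$ are $e^{\mu+\gamma/2}$, $e^{2\mu+2\gamma}$ and $e^{2\mu+\gamma+\phi\gamma}$.

For the exponential Hawkes process, Steps 2 and 3 apply for all $p$ and $a$. The stationary mean count is $\bar\lambda=\eta/(1-\vartheta)$. With $\kappa=\alpha(1-\vartheta)$, the covariance density is $\frac12\bar\lambda\kappa\{(1-\vartheta)^{-2}-1\}e^{-\kappa|u|}$ \citep{Haw71}. So the covariance of the counts at lag $j\ge1$ is
\[
\frac{\bar\lambda}{2\kappa}\{(1-\vartheta)^{-2}-1\}(1-e^{-\kappa})^2e^{-\kappa(j-1)} .
\]
The mean and the first two lags determine $\bar\lambda$, $\kappa$ and $\vartheta$ in turn.

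In each of the three models, $\theta$ is thus a smooth function of a smooth vector $\tau(\theta)$ of stationary moments. This gives Condition \ref{c:glob}(iii) and shows that $\dot\tau$ has rank $d$. Let $T_n$ be the corresponding sample moments. Their summands have bounded fourth moments, and Condition \ref{c:glob}(ii) holds for every $a$. So the biases of the summands are summable, and so are their covariances, by the covariance inequality for mixing sequences. Hence $\E_\theta|T_n-\tau(\theta)|^2\le C/n$, and Remark \ref{rem:nonsing} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:lan}}\label{app:lan}

In the first two lemmas we work under $\Ps$, fix $c\in\R^d$, and replace $s$ by $c^\T s$. Thus $S,A,B,V_n,I$ and $J$ are scalars there. Since $\beta_n\to0$, the stationary process is mixing, and every power of the shift is ergodic. We use the central limit theorem for stationary ergodic square integrable martingale differences \citep{Bil61}.

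\begin{lem}\label{lem:clt}
The sequence $B_{0,n}/\sqrt n$ converges in law to $\N(0,J)$, and $B_{0,n}^2/n$ is uniformly integrable. For every bounded Lipschitz function $\varphi$,
\[
\Es\Big[\varphi\Big(\frac{S_{0,n}-B_{0,n}}{\sqrt n}\Big)\,\Big|\,\G_{0,n}\Big]\to\int\varphi\,d\N(0,I-J)\quad\text{in }L^1 .
\]
\end{lem}

\begin{proof}
Fix $l$ and let $q=\lfloor n/l\rfloor$. Put $B_i=B_{(i-1)l,il}$ and $D_i=S_{(i-1)l,il}-B_i$. Apply \eqref{eq:pyth} to the partition $0,l,\dots,ql,n$. The last, incomplete block contributes terms that are bounded in $L^2$. Hence both
\begin{equation}\label{eq:approx}
\frac1n\Es\Big(B_{0,n}-\sum_{i\le q}B_i\Big)^2\quad\text{and}\quad\frac1n\Es\Big(S_{0,n}-B_{0,n}-\sum_{i\le q}D_i\Big)^2
\end{equation}
converge to $V_l/l-J$ as $n\to\infty$. This limit tends to zero as $l\to\infty$.

The $B_i$ are stationary ergodic martingale differences, so $n^{-1/2}\sum_{i\le q}B_i\to^d\N(0,V_l/l)$. Letting $l\to\infty$ proves the first claim. Convergence in law together with $V_n/n\to J$ gives the uniform integrability.

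Let $\mathcal H$ be the $\sigma$-field attached to this partition in the proof of Proposition \ref{prop:sub}. Given $\mathcal H$, the $D_i$ are independent and centered. The conditional law $\Gamma_i$ of $D_i$ is its law given $\G_{(i-1)l,il}$. It does not depend on $n$, and $(\Gamma_i)$ is stationary and ergodic. Almost surely, for every integer $M\ge0$,
\[
\frac1q\sum_{i\le q}\int_{|x|>M}x^2\,\Gamma_i(dx)\to\Es[D_1^2;|D_1|>M].
\]
These limits give the convergence of the variances and Lindeberg's condition. Since $\Es D_1^2=lI-V_l$,
\[
\Es\Big[\varphi\Big(n^{-1/2}\sum_{i\le q}D_i\Big)\,\Big|\,\mathcal H\Big]\to\int\varphi\,d\N(0,I-V_l/l)
\]
almost surely and in $L^1$. Now take the conditional expectation given $\G_{0,n}\subset\mathcal H$, use \eqref{eq:approx} and the Lipschitz property, and let $l\to\infty$.
\end{proof}

The next lemma is the only place where Condition \ref{c:erg}(ii) is used.

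\begin{lem}\label{lem:ends}
$\Es(B_{0,n}-A_{0,n})^2=o(n)$.
\end{lem}

\begin{proof}
Let $\epsilon>0$ and choose $m$ with $\sigma_m<\epsilon$. Truncating the density of the absolutely continuous part of $\tilde P_m$, we find a set $H$ and a constant $M$ such that
\begin{equation}\label{eq:dom}
\tilde P_m(H^c)\le\epsilon,\qquad \mathbf 1_H\tilde P_m\le MP_m .
\end{equation}
The two laws have the same $(y,x')$ marginal and the same $(x,y)$ marginal. So the domination in \eqref{eq:dom} also holds, almost surely, for the conditional laws of $x$ given $(y,x')$, and of $x'$ given $(x,y)$.

Write $\mathbf Y=Y_{-m+1:n+m}$ and
\[
U_n=n^{-1/2}B_{0,n},\qquad U_n'=n^{-1/2}B_{-m,n+m}=f_n(X_{-m},\mathbf Y,X_{n+m}).
\]
For the partition $-m,0,n,n+m$, the right side of \eqref{eq:pyth} is $2V_m+V_n-V_{n+2m}=o(n)$. Therefore
\begin{equation}\label{eq:UU}
\Es(U_n-U_n')^2\to0 .
\end{equation}

Given $(X_0,\mathbf Y,X_n)$, the states $X_{-m}$ and $X_{n+m}$ are independent by the Markov property, with laws
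\[
\Ps(X_{-m}\in\cdot\mid Y_{-m+1:0},X_0)\quad\text{and}\quad\Ps(X_{n+m}\in\cdot\mid X_n,Y_{n+1:n+m}).
\]
Using independent auxiliary randomness, draw $X^-$ from $\Ps(X_{-m}\in\cdot\mid Y_{-m+1:0})$ and $X^+$ from $\Ps(X_{n+m}\in\cdot\mid Y_{n+1:n+m})$. Put $\tilde U_n=f_n(X^-,\mathbf Y,X^+)$. Each of the triples $(X^-,Y_{-m+1:0},X_0)$ and $(X_n,Y_{n+1:n+m},X^+)$ has law $\tilde P_m$, so both lie in $H$ with probability at least $1-2\epsilon$. Condition on $(X_0,\mathbf Y,X_n)$, which determines $U_n$, and apply the conditional form of \eqref{eq:dom} at each end. This gives
\[
\Ps(|U_n-\tilde U_n|>\epsilon)\le2\epsilon+M^2\,\Ps(|U_n-U_n'|>\epsilon)=2\epsilon+o(1).
\]

Given $\mathbf Y$, the variables $U_n$ and $\tilde U_n$ are independent. Let $U_n^*$ be a further independent draw from the law of $U_n$ given $\mathbf Y$. Then $(U_n^*,\tilde U_n)$ has the same law as $(U_n,\tilde U_n)$. Hence the event $E_n=\{|U_n-U_n^*|>2\epsilon\}$ has probability at most $4\epsilon+o(1)$. Moreover
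\[
\Es(U_n-\Es[U_n\mid\mathbf Y])^2=\tfrac12\Es(U_n-U_n^*)^2\le2\epsilon^2+\Es[U_n^2+U_n^{*2};E_n].
\]
The common law of $U_n$ and $U_n^*$ does not depend on $m$, and $(U_n^2)$ is uniformly integrable. So the upper limit of the right side is at most some $\delta(\epsilon)$ which tends to zero with $\epsilon$. By \eqref{eq:UU} the same bound holds with $U_n'$ in place of $U_n$. Finally, by stationarity,
\[
\Es(U_n'-\Es[U_n'\mid\mathbf Y])^2=n^{-1}\Es(B_{0,n+2m}-A_{0,n+2m})^2 .
\]
Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

We now return to vector notation. For a stationary start the next expansion is classical \citep{Rou72}.

\begin{lem}\label{lem:complete}
$\log L_n^c(\theta_n)=n^{-1/2}h^\T S_{b_n,n}-\frac12h^\T Ih+o_\PP(1)$.
\end{lem}

\begin{proof}
Work first under $\Ps$. Put $\zeta_t=\sqrt{k_{\theta_n}(X_{t-1},Z_t)}-1$. By Condition \ref{c:dqm}(i), $\zeta_t-h^\T s_t/(2\sqrt n)$ has second moment $o(1/n)$. Let $t$ range over $1,\dots,n$. Then $\max_t|\zeta_t|\to0$ in probability. By the ergodic theorem, $\sum\zeta_t^2$ and $\sum\Es[\zeta_t^2\mid X_{t-1}]$ both tend to $h^\T Ih/4$ in probability. By orthogonality of martingale differences,
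\[
2\sum(\zeta_t-\Es[\zeta_t\mid X_{t-1}])=n^{-1/2}h^\T S_{0,n}+o_{\Ps}(1).
\]
Also $2\Es[\zeta_t\mid X_{t-1}]=-\Es[\zeta_t^2\mid X_{t-1}]$, because $k_{\theta_n}$ is a density. Use $2\log(1+x)=2x-x^2(1+o(1))$ and $\Es|S_{0,b_n}|^2=o(n)$. For each fixed $j$ we get
\[
\sum_{t=j+1}^n\log k_{\theta_n}(X_{t-1},Z_t)-n^{-1/2}h^\T S_{b_n,n}+\tfrac12h^\T Ih\to0
\]
in $\Ps$-probability. For large $n$ this expression is a function of $(X_j,Z_{j+1},Z_{j+2},\dots)$, whose laws under $\PP$ and $\Ps$ are at distance $\|\nu Q^j-\pi\|$. Since $L_j^c(\theta_n)\to1$ in $\PP$-probability, letting $j\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lan}]
Lemma \ref{lem:ends} and Proposition \ref{prop:sub} give $n^{-1}\Es[A_{0,n}^{\otimes2}]\to J$. Put
\[
R_n=n^{-1/2}h^\T(S_{b_n,n}-A_{b_n,n}),\qquad\mathcal D_n=\sigma(X_{b_n},Y_{b_n+1:n}),
\]
and let $R\sim\N(0,h^\T(I-J)h)$. By Lemmas \ref{lem:clt} and \ref{lem:ends}, under $\Ps$ we have $\Delta_n\to^d\N(0,J)$ and, for bounded Lipschitz $\varphi$,
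\[
\sup\big|\Es[\xi\{\varphi(R_n)-\E\varphi(R)\}]\big|\to0 ,
\]
where the supremum is over $\mathcal D_n$-measurable $\xi$ with $|\xi|\le1$. Both statements concern only $(X_{b_n},Z_{b_n+1},\dots)$. As $\|\nu Q^{b_n}-\pi\|\to0$, they hold under $\PP$ too. By the Markov property, adjoining $Y_{1:b_n}$ to $\mathcal D_n$ does not change the conditional law of $R_n$. Hence
\begin{equation}\label{eq:cond}
\E[\varphi(R_n)\mid Y_{1:n}]\to\E\varphi(R)\quad\text{in }L^1(\PP).
\end{equation}
In particular $\Delta_n$ and $R_n$ converge jointly to independent normal limits.

By Lemma \ref{lem:complete}, $L_n^c(\theta_n)=\exp\{h^\T\Delta_n+R_n-\frac12h^\T Ih+o_\PP(1)\}$. These variables have mean one, and so does their limit in law. They are therefore uniformly integrable. Let $\varphi_M(x)=\min(e^x,M)$ and
\[
G_{n,M}=\varphi_M(h^\T\Delta_n)\,\varphi_M(R_n)\,e^{-h^\T Ih/2}.
\]
Joint convergence and uniform integrability give $\lim_M\limsup_n\E|L_n^c(\theta_n)-G_{n,M}|=0$. Take conditional expectations given $Y_{1:n}$ and use \eqref{eq:lik} and \eqref{eq:cond}. We obtain
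\[
\lim_{M\to\infty}\limsup_{n\to\infty}\E\big|L_n(\theta_n)-\varphi_M(h^\T\Delta_n)\,\E[\varphi_M(R)]\,e^{-h^\T Ih/2}\big|=0 .
\]
Since $(\Delta_n)$ is tight and $\E\varphi_M(R)\to e^{h^\T(I-J)h/2}$, this proves \eqref{eq:lan}. The limit under $\PP_{\theta_n}$ follows from Le Cam's third lemma \citep[Example 6.7]{vdV98}.
\end{proof}

\section{Proof of Theorem \ref{thm:mle}}\label{app:mle}

Take $\theta'=\theta^*$ in Condition \ref{c:glob}(i), truncate the inner integral, and let $t\to\infty$. This gives the hypothesis of Lemma \ref{lem:dqm} with $\lambda=\pi$. So Condition \ref{c:dqm} holds and Theorem \ref{thm:lan} applies.

Next apply Lemma \ref{lem:dqm} with $\lambda$ the law of $X_{t-1}$ under $\PP_\theta$. For every interior $\theta$, it shows that the $s_\theta(X_{t-1},Z_t)$ are martingale differences under $\PP_\theta$. The inequalities of Burkholder and Minkowski give, uniformly in such $\theta$ and in $n$,
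\begin{equation}\label{eq:burk}
\E_\theta|n^{-1/2}\p_\theta\log L_n^c(\theta)|^p\le C .
\end{equation}
By \eqref{eq:pa} we can fix $r\in(d,p)$ and $a'\in(0,a)$ with
\begin{equation}\label{eq:ra}
2a'(1-r/p)>d .
\end{equation}

\begin{lem}\label{lem:tests}
For all large $R$ and $n$ there is an event $E_{n,R}\in\sigma(Y_{1:n})$ such that $\PP(E_{n,R}^c)\le C(R^{-2a'}+n^{-a'})$ and
\[
\PP_\theta(E_{n,R})\le C(\sqrt n|\theta-\theta^*|)^{-2a'}\quad\text{whenever }\sqrt n|\theta-\theta^*|\ge R .
\]
The constant $C$ does not depend on $n$, $R$ or $\theta$.
\end{lem}

\begin{proof}
Write $\Es_\theta$ for the stationary expectation under $\theta$.

\textbf{Step 1. Separation near $\theta^*$.} Let $f_l(Y_{1:l})=\arctan\Delta_l$, taken coordinatewise. If $h_l\to h$, Theorem \ref{thm:lan} shows that the mean of $f_l$ under $\theta^*+h_l/\sqrt l$ tends to $\psi(h)=\E\arctan(Jh+\Delta)$, where $\Delta\sim\N(0,J)$. The $i$th coordinate of $\psi(h)$ is an odd, strictly increasing function of $(Jh)_i$. So $\psi$ vanishes exactly at $h=0$. Also $f_l$ ignores the first $b_l$ observations, so $|\E_\theta f_l-\Es_\theta f_l|\le Cb_l^{-a}$ by Condition \ref{c:glob}(ii). By compactness of $\{1\le|h|\le2\}$, there are $c>0$ and $l_0$ such that
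\begin{equation}\label{eq:sep}
|\Es_\theta f_l-\Es f_l|\ge3c\quad\text{if }l\ge l_0\text{ and }1\le\sqrt l\,|\theta-\theta^*|\le2 .
\end{equation}

\textbf{Step 2. Separation away from $\theta^*$.} For bounded $f$, the map $\theta\mapsto\E_\theta f(Y_{t+1:t+l})$ is continuous by Scheff\'e's lemma. Its limit $\Es_\theta f$ as $t\to\infty$ is uniform, and hence continuous too. By Condition \ref{c:glob}(iii) and compactness, there are $l_1$ and a finite vector $f_*(Y_{1:l_1})$ of indicators such that, after decreasing $c$,
\[
|\Es_\theta f_*-\Es f_*|\ge3c\quad\text{if }|\theta-\theta^*|\ge l_0^{-1/2}.
\]

\textbf{Step 3. Concentration.} Let $f$ be $f_*$ or one of the $f_l$, let $l$ be its block length, and suppose that $x=n/l$ is large. Put $N=\lceil\log^2x\rceil$ and $g=\lfloor n/(2N)\rfloor$, so that $g\ge l$ and $g\ge x/(4N)$. Let $T_n(f)$ be the average of $f$ over the $N$ blocks of length $l$ that follow the times $(2i-1)g$, $1\le i\le N$.

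The first $i-1$ blocks are $\F_{(2i-2)g}$-measurable. Applying Condition \ref{c:glob}(ii) successively for $i=1,\dots,N$, we see that under $\PP_\theta$ the joint law of the blocks is within $CNg^{-a}$ of that of $N$ independent stationary blocks. Hoeffding's inequality then gives, for some $c'>0$ and uniformly in $\theta$ and $f$,
\begin{equation}\label{eq:conc}
\PP_\theta(|T_n(f)-\Es_\theta f|>c)\le Ce^{-c'N}+CNg^{-a}\le C(n/l)^{-a'}.
\end{equation}

\textbf{Step 4. The event.} Let $E_{n,R}$ be the event that $|T_n(f)-\Es f|\le c$ for $f=f_*$, and for every $f=f_l$ with $l=4^il_0$, $i\ge0$, and $n/l\ge R^2/4$. Summing \eqref{eq:conc} over this geometric sequence bounds $\PP(E_{n,R}^c)$.

Let $\delta=|\theta-\theta^*|\ge R/\sqrt n$. If $\delta<l_0^{-1/2}$, choose $l=4^il_0$ with $1\le\sqrt l\,\delta\le2$. Then $n/l\ge n\delta^2/4\ge R^2/4$, and \eqref{eq:sep} and \eqref{eq:conc} give $\PP_\theta(E_{n,R})\le C(n\delta^2)^{-a'}$. If $\delta\ge l_0^{-1/2}$, use $f_*$ and the boundedness of $\Theta$.
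\end{proof}

For $h\in H_n=\sqrt n(\Theta-\theta^*)$ put
\[
\ell_n(h)=L_n(\theta^*+h/\sqrt n),\qquad\ell_n^c(h)=L_n^c(\theta^*+h/\sqrt n),
\]
and set $\ell_n=0$ outside $H_n$. Let $e_n(h)=\exp(h^\T\Delta_n-\frac12h^\T Jh)$.

\begin{lem}\label{lem:unif}
Almost surely $\ell_n$ is continuous on $H_n$. For every $R$,
\begin{equation}\label{eq:unif}
\sup_{|h|\le R}|\ell_n(h)-e_n(h)|\to0\quad\text{in probability}.
\end{equation}
For every $\epsilon>0$,
\begin{equation}\label{eq:tail}
\lim_{R\to\infty}\limsup_{n\to\infty}\PP\Big(\sup_{|h|\ge R}\ell_n(h)+\int_{|h|\ge R}\ell_n(h)dh>\epsilon\Big)=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $W_n(h)=\ell_n^c(h)(1+|\p_h\log\ell_n^c(h)|^r)$. For $E\in\F_n$ and $h$ in the interior of $H_n$, a change of measure, H\"older's inequality and \eqref{eq:burk} give
\begin{equation}\label{eq:W}
\E[\mathbf 1_EW_n(h)]\le C\,\PP_{\theta^*+h/\sqrt n}(E)^{1-r/p}.
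\end{equation}

The function $u=(\ell_n^c)^{1/r}$ is continuously differentiable, and $u^r+|\p_hu|^r\le W_n$. Since $r>d$, the $W^{1,r}$ norm on a bounded convex domain controls the supremum norm and the H\"older norm of order $1-d/r$ \citep[Theorem 4.12]{AF03}. By convexity of $\Theta$, every point of $H_n$ is the vertex of a cone in $H_n$ that is congruent to one fixed cone of diameter at most one. Hence
\begin{align}
\ell_n^c(h)&\le C\int_{H_n\cap\{|h'-h|\le1\}}W_n(h')dh',\qquad h\in H_n,\label{eq:sob1}\\
|\ell_n^c(h_1)-\ell_n^c(h_2)|&\le C_R|h_1-h_2|^{1-d/r}\int_{|h'|\le R}W_n(h')dh',\qquad|h_1|,|h_2|\le R .\label{eq:sob2}
\end{align}
The second bound holds once $H_n$ contains the ball of radius $R$. It uses $|u_1^r-u_2^r|\le r\max(u_1,u_2)^{r-1}|u_1-u_2|$.

By \eqref{eq:W} and \eqref{eq:sob1}, $\sup_h\ell_n^c(h)$ is integrable. Dominated convergence in \eqref{eq:lik} then gives the continuity of $\ell_n$. Taking conditional expectations in \eqref{eq:sob2} shows that the H\"older constant of $\ell_n$ on $\{|h|\le R\}$ is bounded in probability. The same is true of $e_n$. Together with the pointwise convergence in \eqref{eq:lan}, this proves \eqref{eq:unif}.

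The event $E_{n,R}$ depends only on the observations. So \eqref{eq:sob1}, \eqref{eq:W} and Lemma \ref{lem:tests} give
\begin{align*}
\E\Big[\mathbf 1_{E_{n,R}}\Big(\sup_{|h|\ge R+1}\ell_n(h)+\int_{|h|\ge R+1}\ell_n(h)dh\Big)\Big]
&\le C\int_{H_n\cap\{|h|\ge R\}}\E[\mathbf 1_{E_{n,R}}W_n(h)]dh\\
&\le C\int_{|h|\ge R}|h|^{-2a'(1-r/p)}dh .
\end{align*}
By \eqref{eq:ra} this tends to zero as $R\to\infty$. Markov's inequality and the bound on $\PP(E_{n,R}^c)$ give \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mle}]
Put $\hat h_n=\sqrt n(\hat\theta_n-\theta^*)$ and $\tilde h_n=J^{-1}\Delta_n$. Since $\ell_n(\hat h_n)\ge\ell_n(0)=1$, \eqref{eq:tail} shows that $(\hat h_n)$ is tight. On compact sets $e_n$ is bounded away from zero in probability, so \eqref{eq:unif} also holds for the logarithms. With probability tending to one, therefore,
\[
0\le\log\ell_n(\hat h_n)-\log\ell_n(\tilde h_n)=-\tfrac12(\hat h_n-\tilde h_n)^\T J(\hat h_n-\tilde h_n)+o_\PP(1).
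\]
This proves (i). It also gives $2\log\ell_n(\hat h_n)=\Delta_n^\T J^{-1}\Delta_n+o_\PP(1)$, which proves (ii).

Let $\varpi$ be the prior density, extended by zero outside $\Theta$. It is bounded, and continuous at $\theta^*$. From \eqref{eq:unif}, \eqref{eq:tail} and the tightness of $(\Delta_n)$,
\[
\int_{\R^d}\big|\ell_n(h)\varpi(\theta^*+h/\sqrt n)-e_n(h)\varpi(\theta^*)\big|\,dh\to0\quad\text{in probability}.
\]
The integral of $e_n$ is at least $(2\pi)^{d/2}(\det J)^{-1/2}$, so we may normalize both terms. The posterior law of $h$ is thus within $o_\PP(1)$ of $\N(\tilde h_n,J^{-1})$ in total variation. Recentering at $\hat h_n=\tilde h_n+o_\PP(1)$ proves (iii).
\end{proof}

\end{document}
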